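\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
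\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sharblies and the integral high-dimensional cohomology of $\SL_n(\Z)$]{Stellar subdivisions, sharblies, and the integral high-dimensional cohomology of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in each degree, the integral homology of $\SL_n(\Z)$ with Steinberg module coefficients vanishes for all large $n$. We deduce this from a resolution of the Steinberg module whose generators in each degree involve a bounded number of coordinates. We also show that for every $k$, Rognes' common basis complex of $\Z^n$ is $(n+k)$-connected for all large $n$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the cohomology of $\SL_n\Z$, including its torsion, near the virtual cohomological dimension $\binom n2$. We write $\St_n$ for the Steinberg module of $\Q^n$ with \emph{integer} coefficients. If $(n+1)!$ is invertible in a ring $A$, then Borel--Serre duality \cite{BoSe} gives
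\[ H^{\binom n2-k}(\SL_n\Z;A)\cong H_k(\SL_n\Z;\St_n\otimes A).\]
Ash--Miller--Patzt \cite{AMP} and Brown--Chan--Galatius--Payne \cite{BCGP} used Hopf algebra structures to find many nonzero rational classes with $k\ge n-1$. Church--Farb--Putman \cite{CFP14} conjectured that there are none for $k<n-1$, so that each fixed codimension eventually vanishes.

The case $k=0$ is due to Lee--Szczarba \cite{LS}. The case $k=1$ is due to Church--Putman \cite{CP}, and Miller--Nagpal--Patzt \cite{MNP} proved an integral version of it. Br\"uck--Miller--Patzt--Sroka--Wilson \cite{BMPSW} settled $k=2$. Deng \cite{Deng} recently proved the whole rational conjecture using automorphic forms, a method that does not see torsion. We prove eventual vanishing in every codimension over the integers.

\begin{atheorem}\label{A}
For every $k\ge0$ there is a number $N(k)$ with the following property. If $r\ge0$, $n\ge N(k)+r$, and $M=(\Z^n)^{\otimes r}$, then
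\[ H_k(\SL_n\Z;\St_n\otimes M)=H_k(\GL_n\Z;\St_n\otimes M)=H_k(\GL_n\Z;\St_n\otimes M\otimes\det)=0.\]
\end{atheorem}

The case $r=0$ has the following consequences. The second also uses Deng's theorem.

\begin{corollary}\label{introcor}
Fix $k\ge0$.
\begin{enumerate}[(i)]
\item For all large $n$, the map from $H^{\binom n2-k}(\SL_n\Z;\Z)$ to Farrell cohomology is an isomorphism, and $H^{\binom n2-k}(\SL_n\Z;\F_p)=0$ for every prime $p>n+1$.
\item All but finitely many primes $p$ satisfy $H_k(\SL_n\Z;\St_n\otimes\F_p)=0$ for every $n\ge k+2$.
\end{enumerate}
\end{corollary}

Vanishing for $k\le2$ is explained by small partial resolutions of $\St_n$. Ash--Rudolph \cite{AR} showed that $\St_n$ is generated by the bases of $\Z^n$. Bykovski\u\i\ \cite{Byk} showed that the relations are generated by ones that involve two basis vectors and leave the others alone. The next syzygies were described in \cite{BMPSW}. We show that such a description exists in every degree.

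To state this, we use the sharbly resolution $\Sh_{n,*}\to\St_n$, as in \cite{AMP}. Its generators in degree $k$ are the sets of $n+k$ vectors in $\Z^n$ that span $\Q^n$. Let $\Sh^{\le b}_{n,*}$ be the subcomplex generated by the sets that consist of vectors in a summand of rank at most $b$, together with a basis of a complement. The \emph{height} of a chain is the largest absolute value of a determinant of $n$ vectors from one of its terms.

\begin{atheorem}\label{B}
For every $k\ge0$ there are constants $b$ and $C$ such that for all $n$ the sequence
\[ \Sh^{\le b}_{n,k}\longrightarrow\dots\longrightarrow\Sh^{\le b}_{n,0}\longrightarrow\St_n\longrightarrow0\]
is exact. Moreover, for $j<k$, every boundary in $\Sh^{\le b}_{n,j}$ of height $D$ is the boundary of an element of $\Sh^{\le b}_{n,j+1}$ of height at most $CD$.
\end{atheorem}

Let $\CB_n(\Z)$ be the common basis complex. Its vertices are the nonzero proper summands of $\Z^n$, and a set of summands is a simplex if all of them are spanned by subsets of one basis. Rognes \cite{Rog} introduced it to describe the rank filtration of algebraic $K$-theory, and its equivariant homology gives the indecomposables of the Hopf algebra of \cite{AMP}. Rognes conjectured that for local rings and Euclidean domains its reduced homology is concentrated in degree $2n-3$. This holds for fields by Miller--Patzt--Wilson \cite{MPW}, but it was recently found to be false in general \cite{Cex}. We prove an asymptotic form of it for the integers.

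\begin{atheorem}\label{C}
For every $k\ge0$, the complex $\CB_n(\Z)$ is $(n+k)$-connected for all large $n$.
\end{atheorem}

The main argument is elementary and has two steps. We first deform the sharbly complex in degrees $\le k$ into chains whose height is bounded \emph{independently of $n$}. Coning off a suitable lattice vector halves a determinant, but the choices made on different faces interfere with one another. We control this by using the pigeonhole principle to choose vectors whose supports, after a subdivision, are almost disjoint. In the second step, we observe that a sharbly of bounded height in large rank can be subdivided so that every term splits off a basis vector.

\begin{remark}
Lowering determinants by coning off a lattice vector is the idea of Ash--Rudolph \cite{AR}. Gunnells \cite{Gun} extended it to sharblies of degree one by subdividing compatibly along faces. His algorithm works well in practice, but he did not prove that it terminates. Voronoi reduction gives a height bound in every degree, but this bound depends on $n$.
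\end{remark}

\begin{remark}
Our constants are effective, but they are towers of exponentials of height $O(k^2)$. We do not obtain a linear range in Theorem \ref{A}, and we do not prove Rognes' conjecture for $\Z$.
\end{remark}

\begin{remark}
The Euclidean property of $\Z$ enters the main argument through the fact that every rational number is within $1/2$ of an integer. Some input of this kind is necessary, because the analogue of Theorem \ref{A} fails for $k=0$ over number rings with nontrivial class group \cite{CFP19}.
\end{remark}

\section{Heights and cores of sharblies}

Let $\cV$ contain one vector from each pair $\pm v$ of nonzero vectors in $\Z^n$. We identify $\cV$ with the set of these pairs, so that $\GL_n\Z$ acts on it. Let $X_n$ be the full simplex on $\cV$, and let $L_n$ be the subcomplex of sets that do not span $\Q^n$. Then
\[\Sh_{n,j}=C_{n+j-1}(X_n,L_n;\Z)\]
is a resolution of $\St_n$, see \cite{LS,AGM} and \cite[Section 2]{AMP}. A \emph{cell of degree $j$} is a subset of $\cV$ with $n+j$ elements that spans $\Q^n$. Once oriented, the cells form a basis of $\Sh_{n,*}$.

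\begin{definition}
The \emph{height} $\hgt(\tau)$ of a finite family $\tau$ of vectors is the largest absolute value of the determinant of $n$ of them. It is zero if $\tau$ does not span.

A vertex $v$ of a cell $\sigma$ is \emph{free} if there is a homomorphism $\lambda_v\colon\Z^n\to\Z$ that sends $v$ to $1$ and the other vertices of $\sigma$ to $0$. The \emph{core} $\sigma^\circ$ is the set of vertices that are not free.
\end{definition}

If $v_1,\dots,v_m$ are the free vertices of $\sigma$ and $W=\bigcap_i\ker\lambda_{v_i}$, then
\[\Z^n=W\oplus\Z v_1\oplus\dots\oplus\Z v_m,\]
and $\sigma^\circ$ is a cell of $W$ without free vertices. A cell $\tau\subseteq\sigma$ contains all the $v_i$, and they are free in $\tau$. In particular $\tau^\circ\subseteq\sigma^\circ$.

The subcomplex $\Sh_{n,*}^{\le b}$ is spanned by the cells with at least $n-b$ free vertices. We set
\[Q_n=\Sh_{n,*}/\Sh_{n,*}^{\le n-1},\]
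with $Q_0=\Z$ in degree zero. Let $B_m\subset\GL_m\Z$ be the group of signed permutation matrices, and let $\sgn$ be the sign of the underlying permutation. The splitting above gives
\begin{equation}\label{gr}
\Sh^{\le b}_{n,*}/\Sh^{\le b-1}_{n,*}\cong\Ind_{\GL_b\Z\times B_{n-b}}^{\GL_n\Z}(Q_b\otimes\sgn).
\end{equation}

The next three sections prove the following theorem.

\begin{theorem}\label{main}
For every $k\ge0$ there is a number $N_0(k)$ such that $H_j(Q_n)=0$ for $j\le k$ and $n\ge N_0(k)$.
\end{theorem}

\section{Chain homotopies built from stellar moves}

In this section, we explain how to glue subdivisions chosen on different cells. The numbers $k$ and $n$ are fixed. Our constructions will not be equivariant.

We enlarge $\cV$ by a set of formal \emph{new vertices}, each labeled by a nonzero vector of $\Z^n$. Different new vertices may have the same label, and the elements of $\cV$ are their own labels. Heights are computed from the labels. Let $C_*$ be the augmented oriented chain complex of the full simplex on the enlarged vertex set. Passing to labels defines a chain map $\pi\colon C_*\to\Sh_{n,*}$, up to a shift of degree.

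A \emph{move} is a pair $\mu=(S,w)$, where $S$ is a finite set of vertices, possibly empty, and $w\notin S$ is a new vertex. We define operators on $C_*$ by
\[h_\mu(\tau)=\begin{cases}[w,\tau]&\text{if }S\subseteq\tau,\\0&\text{otherwise,}\end{cases}\qquad\qquad T_\mu=\id-\partial h_\mu-h_\mu\partial.\]
Suppose $w\notin\tau$. If $S\not\subseteq\tau$, then $T_\mu(\tau)=\tau$. If $S\subseteq\tau$, then $T_\mu(\tau)$ is a signed sum of the simplices obtained by replacing one vertex of $S$ with $w$. This is the usual stellar subdivision.

For a sequence of moves $\mu_1,\dots,\mu_a$, put
\[T=T_{\mu_a}\cdots T_{\mu_1}\quad\text{and}\quad h=\sum_{i=1}^a h_{\mu_i}T_{\mu_{i-1}}\cdots T_{\mu_1}.\]
Then $\id-T=\partial h+h\partial$. The empty sequence gives $T=\id$ and $h=0$.

\begin{definition}
A \emph{flag} is a nonempty chain $c=(\sigma_0\subsetneq\dots\subsetneq\sigma_p)$ of cells of degree at most $k$. Thus $p\le k$. We write $\sigma_c=\sigma_p$.

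A \emph{system of moves} assigns to every flag $c$ a finite, possibly empty, sequence of moves $(S,w)$. We require that no two moves in the system have the same new vertex $w$, that the label of $w$ lies in the $\Q$-span of $\sigma_c^\circ$, and that $S$ consists of vertices of $\sigma_c^\circ$ and new vertices belonging to $c$. We denote the resulting operators by $T_c$ and $h_c$.
\end{definition}

\begin{definition}
Let $\sigma$ be a cell of degree at most $k$, and let $\tau\subseteq\sigma$ be any subset. Consider flags $c_0\subsetneq\dots\subsetneq c_a$ all of whose members contain $\tau$ and are contained in $\sigma$. Note that $a\le k$. Apply to $\tau$ one of the operators $T_{c_i},h_{c_i}$ for $i=0,\dots,a$ in turn, and expand term by term. The simplices that appear are called \emph{descendants of $\tau$ in $\sigma$}. A descendant is \emph{complete} if $\tau$ is a cell and $T_{c_i}$ was used for some $i$.
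\end{definition}

\begin{proposition}\label{glue}
Given a system of moves, there are maps $H\colon\Sh_{n,j}\to\Sh_{n,j+1}$ for $j\le k$ such that $H$ and $\rho=\id-\partial H-H\partial$ have the following properties.
\begin{enumerate}[(i)]
\item For each cell $\sigma$ of degree at most $k$, the chain $\rho(\sigma)$ is the image under $\pi$ of a linear combination of complete descendants in $\sigma$ and descendants in $\sigma$ of nonspanning sets.
\item If no flag of cells contained in $\sigma$ has any moves, then $\rho(\sigma)=\sigma$.
\item $H$ and $\rho$ preserve $\Sh_{n,*}^{\le b}$ for every $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard flags as simplices of the order complex of the poset of cells, and extend operators indexed by flags linearly. For a flag $c$ of dimension $p$, define recursively
\[A_c=\begin{cases}\id&p=0,\\-H_{\partial c}&p>0,\end{cases}\qquad H_c=h_cA_c,\qquad P_c=A_c-[\partial,H_c].\]
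Here $[\partial,H_c]=\partial H_c+(-1)^pH_c\partial$ is the graded commutator. If $p=0$, then $P_c=T_c$. If $p>0$, then $A_{\partial c}=0$, so that $[\partial,A_c]=P_{\partial c}$ and
\[P_c=A_c-(\id-T_c)A_c+h_c[\partial,A_c]=T_cA_c+h_cP_{\partial c}.\]
By induction, $H_c$ is a signed sum of words $h_{c_p}\cdots h_{c_0}$ with $c_0\subsetneq\dots\subsetneq c_p=c$. Likewise, $P_c$ is a signed sum of such words in which one $h_{c_i}$ has been replaced by $T_{c_i}$.

Let $E$ be the complex spanned by the symbols $c\otimes\tau$, where $\tau$ is a cell contained in the smallest member of $c$. Its differential is $\partial c\otimes\tau+(-1)^pc\otimes\partial\tau$, where $\partial c=0$ for $p=0$ and $\partial\tau$ is taken in $\Sh_{n,*}$. Define $\varepsilon\colon E\to\Sh_{n,*}$ by sending $c\otimes\tau$ to $\tau$ if $p=0$, and to zero otherwise.

Let $E(\sigma)$ be the subcomplex where $\sigma_c\subseteq\sigma$. Then $\varepsilon$ is a surjective quasi-isomorphism from $E(\sigma)$ onto the span of the cells contained in $\sigma$. To see this, filter by the degree of $\tau$ and use that the poset of cells between $\tau$ and $\sigma$ is contractible. It follows that in degrees $\le k$ there is a chain map $\delta$ with $\varepsilon\delta=\id$ and $\delta(\sigma)\in E(\sigma)$. Indeed, if $\delta$ is defined on the faces of $\sigma$ and $x\in E(\sigma)$ lifts $\sigma$, then $\delta\partial\sigma-\partial x=\partial x'$ for some $x'\in E(\sigma)\cap\ker\varepsilon$, and we put $\delta(\sigma)=x+x'$.

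Let $\widetilde H(c\otimes\tau)=\pi H_c(\tau)$ and $H=\widetilde H\delta$. The definition of $P_c$ gives
\[(\varepsilon-\partial\widetilde H-\widetilde H\partial)(c\otimes\tau)=\pi P_c(\tau)+\sum_{\tau'}\pm\pi H_c(\tau').\]
The sum runs over the nonspanning facets $\tau'$ of $\tau$, which occur in the boundary in $C_*$ but not in $\Sh_{n,*}$. Composing with $\delta$ proves (i). In the situation of (ii), $H$ vanishes on $\sigma$ and its faces.

For (iii), note that $H(\sigma)$ is the image of a combination of descendants of cells $\tau\subseteq\sigma$. Let $v$ be a free vertex of $\sigma$. Then $v\in\tau$. Since $\sigma_c^\circ\subseteq\sigma^\circ$ for all flags involved, no move removes $v$, and $\lambda_v$ kills all new labels. So $v$ is free in every cell of $H(\sigma)$.
\end{proof}

\section{Lowering the height}

In this section, we construct a system of moves that halves all large heights. Put $L=4k+4$ and $L'=(k+1)L$, and fix an integer $q\ge2$ with
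\begin{equation}\label{q}
\sum_{t=1}^{L'}\binom{L'}t\,2^{2k+1+t}(k+t)^tq^{-t}\le\frac14.
\end{equation}
Let $\Delta\ge\Delta_0$, where $\Delta_0$ depends only on $k$ and is specified below. Flags $c$ with $\hgt(\sigma_c)<\Delta$ get no moves.

Let $c$ be a flag with $\hgt(\sigma_c)\ge\Delta$, and let $I=\sigma_c^\circ$. Choose a set $F\subseteq\sigma_c$ of $n$ vertices whose determinant realizes the height. The group $G=\Z^n/\Z F$ has order $\hgt(\sigma_c)$. Each $g\in G$ has a unique representative
\[\sum_{v\in\sigma_c}x_v(g)v\qquad\text{with }0\le x_v(g)<1,\text{ and }x_v(g)=0\text{ for }v\notin F.\]
Applying $\lambda_v$ shows that $x_v(g)=0$ if $v$ is free. Put $a_v(g)=\lfloor qx_v(g)\rfloor$.

\begin{definition}
By induction on the dimension of $c$, we define partitions $\cP_0,\dots,\cP_L$ of $I$, each refining the previous one.

Let $\cP_0$ be the coarsest partition with the following two properties. Every element of $I\setminus F$ forms a block by itself. Every block is contained in or disjoint from each block of each partition constructed for a proper subflag of $c$.

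For $1\le\ell\le L$, choose a subset $G_\ell\subseteq G$ with $q^{|\cP_{\ell-1}|}+1$ elements. Let $\cP_\ell$ be the coarsest refinement of $\cP_{\ell-1}$ on whose blocks the functions $v\mapsto a_v(g)$ are constant for all $g\in G_\ell$. We write $a_B(g)$ for the value on the block $B$.
\end{definition}

We have
\[|\cP_0|\le k+\prod_{c'}\bigl(|\cP_L(c')|+1\bigr)\quad\text{and}\quad|\cP_\ell|\le|\cP_{\ell-1}|\,q^{|G_\ell|},\]
where $c'$ runs over fewer than $2^{k+1}$ subflags. These recursions bound the number of blocks of all our partitions by a constant $s$ that depends only on $k$. We set $\Delta_0=q^s+1$, so that the sets $G_\ell$ exist.

For $0\le\ell\le L$ and $B\in\cP_\ell$, we introduce a new vertex $u_{\ell,B}$ with label $\sum_{v\in B}v$. This label is nonzero because $B$ is a singleton or a subset of $F$.

Let $\ell\ge1$. A \emph{transversal} is a set $R\subseteq\cP_\ell$ that has exactly one block inside each block of $\cP_{\ell-1}$. For each transversal $R$, the pigeonhole principle gives $g\ne g'$ in $G_\ell$ with $a_B(g)=a_B(g')$ for all $B\in R$. For $B\in\cP_\ell$, choose $\gamma_B\in[-\frac12,\frac12]$ congruent to $(a_B(g)-a_B(g'))/q$ modulo $\Z$. Then $\gamma_B=0$ for $B\in R$. We introduce a new vertex $w_{\ell,R}$ with label
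\begin{equation}\label{w}
\sum_{B\in\cP_\ell\setminus R}\gamma_B\sum_{v\in B}v\;+\;\sum_{v\in I}e_vv,\qquad e_v=x_v(g)-x_v(g')-\frac{a_v(g)-a_v(g')}q.
\end{equation}
Note that $|e_v|<1/q$. The coefficient of $v$ in \eqref{w} is congruent to $x_v(g)-x_v(g')$ modulo $\Z$, and it is zero for $v\notin F$. Hence the label lies in $\Z^n$ and represents $g-g'$. In particular it is nonzero. We call $w=w_{\ell,R}$ a \emph{reducing vertex}, and we put
\[S(w)=\{u_{\ell,B}\mid B\in\cP_\ell\setminus R\}.\]

\begin{definition}
The moves of $c$ are listed in stages $\ell=0,\dots,L$. Stage $\ell$ consists of the moves $(B,u_{\ell,B})$ for all $B\in\cP_\ell$. If $\ell\ge1$, they are followed by the moves $(S(w_{\ell,R}),w_{\ell,R})$ for all transversals $R$.
\end{definition}

\begin{lemma}\label{structure}
Let $\tau'$ be a descendant of $\tau$ in $\sigma$.
\begin{enumerate}[(i)]
\item Any two blocks belonging to the flags that produce $\tau'$ are nested or disjoint. If $u_{\ell,B}$ is inserted at some point, then $B\subseteq\tau$.
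\item The simplex $\tau'$ has at most $L'$ reducing vertices $w$. The sets $S(w)$ are pairwise disjoint, and $\tau'$ omits at most one element of each.
\item If $\tau$ is a cell and $T_c$ was used for a flag $c$ with $\hgt(\sigma_c)\ge\Delta$, then $\tau'$ has at least $L-k$ reducing vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds by the definition of $\cP_0$, and because no move inserts a vertex of $\cV$.

Consider a stage $\ell\ge1$ of one of the flags $c$. In both $T_c$ and $h_c$, a move is reached only after the operators $T_\mu$ of all earlier moves of $c$ have been applied. Call a vertex of $I$ \emph{missing} if it is not in the current simplex. At the start of stage $\ell$, every block of $\cP_{\ell-1}$ has a missing vertex. Let $R_0$ be the set of blocks of $\cP_\ell$ that have a missing vertex at this time. Then $R_0$ contains a transversal, and the first part of stage $\ell$ inserts exactly the vertices $u_{\ell,B}$ with $B\notin R_0$.

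The move for $w_{\ell,R}$ therefore applies only if $R\supseteq R_0$, which forces $R=R_0$. So each stage inserts at most one reducing vertex $w$, and it removes at most one element of $S(w)$ in doing so. Later stages and later flags remove neither $w$ nor elements of $S(w)$. This proves (ii). It also shows that $T_c$ inserts a reducing vertex in every stage in which $R_0$ is a transversal.

For (iii), suppose that $v\ne v'$ lie in the same block of $\cP_{\ell-1}$ and are both missing at the start of stage $\ell$. We claim that neither lies in $\tau$. Otherwise one of them, say $v$, was removed by a move with block $B$ at a time when $v'$ was already missing. Then $v\in B$ and $v'\notin B$. This is impossible, because each block of $\cP_{\ell-1}$ is contained in or disjoint from $B$.

Hence $R_0$ is a transversal whenever $\cP_\ell$ and $\cP_{\ell-1}$ induce the same partition of $I\setminus\tau$. Since $|I\setminus\tau|\le k$, this fails for at most $k$ values of $\ell$.
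\end{proof}

The point of the next estimate is that it depends neither on $n$ nor on the number of blocks.

\begin{lemma}\label{estimate}
Let $\tau'$ be a descendant of $\tau$ in $\sigma$ with at most $n+k+1$ vertices, of which $m$ are reducing. Then
\[\hgt(\tau')\le2^{3k+2-m}\hgt(\tau)+\tfrac14\hgt(\sigma).\]
\end{lemma}

\begin{proof}
Call a vector $\sum_{v\in\sigma}e_vv$ \emph{small} if all $|e_v|\le1/q$. We first consider a matrix with $t$ small columns whose other $n-t$ columns are the sums over subsets of $\tau$, any two of which are nested or disjoint. We claim that the absolute value of its determinant is at most
\begin{equation}\label{laminar}
2^k\hgt(\tau)\quad\text{if }t=0,\qquad\qquad2^{k+t}(k+t)^tq^{-t}\hgt(\sigma)\quad\text{if }t>0.
\end{equation}
We may assume that the subsets are distinct. Remove from each subset the maximal ones that it properly contains. These column operations do not change the determinant, and they leave the sums over disjoint sets $A_1,\dots,A_{n-t}\subseteq\tau$, which we may assume are nonempty. Since $\sum_i(|A_i|-1)\le k+t$, expanding these columns gives $\prod_i|A_i|\le2^{k+t}$ terms. Each term has $n-t$ distinct vertices of $\tau$ as columns, so at most $k+t$ vertices of $\sigma$ contribute to the expansion of each small column. This proves \eqref{laminar}.

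Now let $\varphi\subseteq\tau'$ consist of $n$ vertices, of which $m'$ are reducing. Then $m-k-1\le m'\le L'$. By \eqref{w}, each reducing vertex $w$ is the sum of a small vector and a combination of the elements of $S(w)$ with coefficients in $[-\frac12,\frac12]$. We expand $\det\varphi$ accordingly. Elements of $S(w)\cap\varphi$ give a repeated column and do not contribute.

Let $d_w=|S(w)\cap(\tau'\setminus\varphi)|$. By Lemma \ref{structure}(ii), we have $|S(w)\setminus\varphi|\le1+d_w$ and $\sum_wd_w\le k+1$. So once we decide which $t$ reducing vertices contribute their small part, at most $\prod_w(1+d_w)\le2^{k+1}$ terms remain. Each has a coefficient of absolute value at most $2^{-(m'-t)}$, and \eqref{laminar} applies to it by Lemma \ref{structure}(i). The terms with $t=0$ contribute at most $2^{2k+1-m'}\hgt(\tau)$. By \eqref{q}, the others contribute at most $\frac14\hgt(\sigma)$.
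\end{proof}

We can now prove the result of this section.

\begin{theorem}\label{lower}
For every $n$ and every $\Delta\ge\Delta_0$, there are maps $H\colon\Sh_{n,j}\to\Sh_{n,j+1}$ for $j\le k$ that preserve all $\Sh^{\le b}_{n,*}$, such that $\rho=\id-\partial H-H\partial$ fixes the chains of height less than $\Delta$ and satisfies
\[\hgt(\rho y)\le\max\bigl(\tfrac12\hgt(y),\,2^{3k+3}\Delta\bigr)\]
for all chains $y$ of degree at most $k$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{glue} to the system of moves above. Only the inequality needs proof, and we may take $y$ to be a cell $\sigma$. Let $\tau'$ be one of the descendants in Proposition \ref{glue}(i), say of $\tau$.

If $\hgt(\tau)<\Delta$, then Lemma \ref{estimate} bounds $\hgt(\tau')$ by $2^{3k+2}\Delta+\frac14\hgt(\sigma)$, which is at most the stated maximum. If $\hgt(\tau)\ge\Delta$, then $\tau$ spans and $\tau'$ is complete. All flags involved have $\hgt(\sigma_c)\ge\Delta$, so Lemma \ref{structure}(iii) gives $m\ge L-k=3k+4$. Lemma \ref{estimate} now gives $\hgt(\tau')\le\frac12\hgt(\sigma)$.
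\end{proof}

\section{Splitting off a basis vector}

We now treat cells of bounded height. Call two vertices $v,v'$ of a cell $\sigma$ \emph{twins} if $v+v'\neq0$ and there is a homomorphism $\lambda\colon\Z^n\to\Z$ with $\lambda(v)=1$ and $\lambda(v')=-1$ that kills the other vertices of $\sigma$.

\begin{lemma}\label{twins}
Let $\sigma$ be a cell of degree at most $k$ and height at most $D$. Every set of more than $K=k+D(2D+1)^k$ vertices of $\sigma$ contains a pair of twins.
\end{lemma}

\begin{proof}
Choose a set $F\subseteq\sigma$ of $n$ vertices whose determinant has absolute value $d=\hgt(\sigma)$. For $v\in F$, let $\xi_v\colon\Q^n\to\Q$ be the corresponding coordinate function. There are at most $d$ possibilities for the class of $\xi_v$ modulo $\Hom(\Z^n,\Z)$. By Cramer's rule, the value of $\xi_v$ on each vertex of $\sigma\setminus F$ lies in $\frac1d\Z\cap[-1,1]$. Our set has more than $d(2d+1)^k$ elements in $F$, so two of them, $v$ and $v'$, share all these data. We take $\lambda=\xi_v-\xi_{v'}$.
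\end{proof}

\begin{proposition}\label{split}
Given $k$ and $D$, the following holds for all large $n$. There are maps $H'\colon\Sh_{n,j}\to\Sh_{n,j+1}$ for $j\le k$ that preserve $\Sh^{\le n-1}_{n,*}$, such that $\rho'=\id-\partial H'-H'\partial$ sends all chains of degree at most $k$ and height at most $D$ into $\Sh^{\le n-1}_{n,*}$.
\end{proposition}

\begin{proof}
Let $K'=K+(k+1)2^{k+2}$ and assume $n>K'+2(k+1)^2$. Consider the flags $c$ with $\hgt(\sigma_c)\le D$ and $|\sigma_c^\circ|>K'$. By induction on the dimension of $c$, choose $k+1$ disjoint pairs of twins of $\sigma_c$ in $\sigma_c^\circ$ that are also disjoint from the pairs chosen for proper subflags. This is possible by Lemma \ref{twins}. For each chosen pair, give $c$ a move $(\{v,v'\},u)$, where $u$ has label $v+v'$. All other flags get no moves. Let $H'$ be given by Proposition \ref{glue}.

Let $\sigma$ have height at most $D$. Descendants of nonspanning sets do not span, so they are killed by $\pi$. It remains to find a free vertex in each complete descendant $\tau'$ of a cell $\tau$ in $\sigma$ with $\pi(\tau')\ne0$. Say that $T_c$ was used. The pairs belonging to the flags that produce $\tau'$ are pairwise disjoint, and there are at most $(k+1)^2$ of them.

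Suppose that $c$ has moves. Since $|\sigma_c\setminus\tau|\le k$, one of its pairs $\{v,v'\}$ lies in $\tau$. Then $\tau'$ contains exactly one of $v,v'$. Its other labels are $v+v'$ and sums of vertices in $\tau\setminus\{v,v'\}$. These are all killed by $\lambda$, so the remaining twin is free.

Suppose that $c$ has no moves. Then $|\tau^\circ|\le|\sigma_c^\circ|\le K'$, so $\tau$ has more than $2(k+1)^2$ free vertices. One of them lies in none of the pairs, and it is free in $\tau'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\rho$ from Theorem \ref{lower} with $\Delta=\Delta_0$, and take $\rho'$ from Proposition \ref{split} with $D=2^{3k+3}\Delta_0$. This only requires $n$ to be large in terms of $k$. Both maps descend to $Q_n$ and induce the identity on $H_j(Q_n)$ for $j\le k$. If $y\in\Sh_{n,j}$, then $\rho^iy$ has height at most $D$ for large $i$. Thus $\rho'\rho^iy$ is zero in $Q_n$.
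\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $b=N_0(k)$. By Theorem \ref{main} and \eqref{gr}, the complex $\Sh_{n,*}/\Sh_{n,*}^{\le b}$ has no homology in degrees $\le k$. This gives exactness.

Let $z=\partial y$ have height $D\ge1$, where $y\in\Sh^{\le b}_{n,j+1}$ and $j<k$. Apply Theorem \ref{lower} with $\Delta=\Delta_0D$. Then $z=\rho^iz=\partial\rho^iy$ for all $i$. The chain $\rho^iy$ lies in $\Sh^{\le b}_{n,j+1}$, and for large $i$ it has height at most $2^{3k+3}\Delta_0D$.
\end{proof}

\section{Vanishing and connectivity}

In this section, we deduce the remaining results of the introduction from Theorem \ref{main}.

We need one classical stability statement. There is a number $m(k)$ such that, for every prime $p$, the map
\begin{equation}\label{stab}
H_j(B_m;\F_p\otimes\sgn)\longrightarrow H_j(B_{m+1};\F_p\otimes\sgn)
\end{equation}
is an isomorphism for $j\le k$ and $m\ge m(k)$. For $p=2$, this is homological stability for wreath products \cite[Proposition 1.6]{HW}. For odd $p$, the source is $H_j(S_m;\F_p\otimes\sgn)$. This is a natural summand of the homology of the alternating group, which stabilizes by Hausmann \cite{Hau}. See also \cite{RWW}.

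\begin{proof}[Proof of Theorem \ref{A}]
The module $\Z[\GL_n\Z/\SL_n\Z]$ is an extension of the trivial module by $\det$, so it suffices to treat $\GL_n\Z$. The groups in question are finitely generated by \cite{BoSe}. We may therefore replace $M$ by $M_n=(\F_p^n)^{\otimes r}$, as long as our range does not depend on $p$.

We compute with the resolution $\Sh_{n,*}$, filtered by the subcomplexes $\Sh^{\le b}_{n,*}$. By \eqref{gr} and Shapiro's lemma, the graded pieces have hyperhomology
\begin{equation}\label{pieces}
H_*(\GL_b\Z\times B_m;\,Q_b\otimes\sgn\otimes M_n),\qquad m=n-b.
\end{equation}
If $b\ge N_0(k)$, this vanishes in degrees $\le k$ by Theorem \ref{main}, with or without a twist by $\det$.

Sort the standard basis tensors of $M_n$ by which factors lie in the last $m$ coordinates, and by which of those factors coincide. This writes $M_n$ as a direct sum of modules
\[M'\otimes\Ind_{\{\pm1\}^i\times B_{m-i}}^{B_m}\psi,\]
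where $i\le r$, $M'$ is a $\GL_b\Z$-module, and $\psi$ is a character of $\{\pm1\}^i$. For $m\ge r$, the list of summands does not depend on $m$. By the K\"unneth theorem, \eqref{pieces} is then a direct sum of terms $U_*\otimes H_*(B_{m-i};\F_p\otimes\sgn)$, with $U_*$ nonnegatively graded and independent of $m$.

If $p$ is odd and we twist by $\det$, these terms vanish for $m>r$, because the normal subgroup $\{\pm1\}^{m-i}$ of $B_{m-i}$ acts by a nontrivial character. This settles the twisted case for odd $p$. For $p=2$, the twist is trivial.

It remains to treat the untwisted case. Appending the vector $e_n$ to every cell defines a map
\[t\colon H_k(\GL_{n-1}\Z;\St_{n-1}\otimes M_{n-1})\longrightarrow H_k(\GL_n\Z;\St_n\otimes M_n).\]
It comes from a map of filtered complexes, and on the terms above it is given by \eqref{stab}. Suppose $n\ge N_0(k)+m(k)+r$. Then it is an isomorphism in degrees $\le k$ on every graded piece. Its mapping cone thus has no homology in degrees $\le k$, and $t$ is surjective.

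On the other hand, $t^2$ is multiplication by the class $x\in H_0(\GL_2\Z;\St_2)$ of $[e_1,e_2]$, for the product given by concatenating sharblies. All ordered bases of $\Z^2$ represent $x$, so the relation
\[[e_1,e_2]=[e_1,e_1+e_2]+[e_1+e_2,e_2]\]
gives $x=2x$. Hence $t^2=0$. The theorem follows with $N(k)=N_0(k)+m(k)+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{introcor}]
Let $\Gamma=\SL_n\Z$ and $\nu=\binom n2$. For every $\Gamma$-module $A$, Farrell \cite{Far} constructed an exact sequence
\[H_k(\Gamma;\St_n\otimes A)\longrightarrow H^{\nu-k}(\Gamma;A)\longrightarrow\widehat H^{\nu-k}(\Gamma;A)\longrightarrow H_{k-1}(\Gamma;\St_n\otimes A).\]
For $A=\Z$ and $A=\F_p$, the outer terms vanish for large $n$ by Theorem \ref{A}, independently of $p$. If $p>n+1$, then $\Gamma$ has no $p$-torsion and $\widehat H^*(\Gamma;\F_p)=0$. This proves (i).

Deng \cite{Deng} proved that $H^{\nu-j}(\Gamma;\Q)=0$ for $0\le j<n-1$. So the groups $H_k(\Gamma;\St_n)$ and $H_{k-1}(\Gamma;\St_n)$ are finite for $n\ge k+2$. By Theorem \ref{A}, they are nonzero for only finitely many $n$. Part (ii) follows from the universal coefficient theorem.
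\end{proof}

Call a cell \emph{decomposable} if it is contained in $W_1\cup W_2$ for some splitting $\Z^n=W_1\oplus W_2$ into nonzero summands. Let $Y_n$ be the quotient of $\Sh_{n,*}$ by the subcomplex of decomposable cells.

\begin{lemma}\label{indec}
For every $k$, we have $H_j(Y_n)=0$ for $j\le k$ and all large $n$.
\end{lemma}

\begin{proof}
Since bases generate $\St_n$ \cite{AR}, we have $H_0(Y_n)=0$ for $n\ge2$. We proceed by induction on $k$.

Every cell $\sigma$ has a unique finest splitting $\Z^n=W_1\oplus\dots\oplus W_a$ with $\sigma\subset\bigcup_iW_i$. Indeed, the projections belonging to two such splittings commute, because each of them fixes or kills each vertex of $\sigma$. Filter the kernel of $Q_n\to Y_n$ by the number $a\ge2$. The graded pieces are direct sums of $a$-fold tensor products. A summand of rank $m\ge2$ contributes the factor $Y_m$, and a summand of rank one contributes the acyclic factor $Q_1$.

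By the K\"unneth theorem, such a product has no homology in degrees $\le k$ unless all ranks are at least two and $a\le k$. In that case some rank is at least $n/k$. For large $n$, the corresponding factor has no homology in degrees $\le k-1$, and the other factors have none in degree zero. So the kernel has no homology in degrees $\le k$, and the lemma follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $Z_n\subset X_n$ be the subcomplex of simplices that are nonspanning or decomposable. Then $H_j(Y_n)\cong\widetilde H_{n+j-2}(Z_n)$. For $n\ge4$, the complex $Z_n$ contains the $2$-skeleton of $X_n$ and is simply connected. By Lemma \ref{indec} and the Hurewicz theorem, $Z_n$ is $(n+k)$-connected for large $n$.

Let $\PD_n$ be the poset of nonempty sets $\{W_1,\dots,W_a\}\ne\{\Z^n\}$ of nonzero summands whose sum is direct and is a summand of $\Z^n$. Here $d\le d'$ if every member of $d$ is contained in a member of $d'$. Br\"uck--Piterman--Welker \cite{BPW} proved that $\PD_n$ is homotopy equivalent to $\CB_n(\Z)$.

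Send a simplex $\tau$ of $Z_n$ to its finest splitting as a cell of the lattice $\Q\tau\cap\Z^n$. This splitting is $\le\{W_1,\dots,W_a\}$ if and only if $\tau\subset\bigcup_iW_i$. So we have a map of posets from the simplices of $Z_n$ to $\PD_n$, and each of its lower fibers is the poset of simplices of a full simplex. By Quillen's fiber lemma \cite[Proposition 1.6]{Qui}, it is a homotopy equivalence.
\end{proof}

\end{document}
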